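\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\opD}{\mathcal{D}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\mm}{\mathrm{m}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[The multiplier threshold is not computable]{The optimal multiplier threshold for sub-Laplacians is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
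To every integer polynomial $P$ in $n$ variables we attach an explicit sub-Laplacian $\opL_P$ of Grushin type, with rational coefficients, on a closed $d$-dimensional manifold independent of $P$. If $P$ has no integer zero, then $\opL_P$ satisfies a Mihlin--H\"ormander theorem under the Euclidean condition $s>d/2$. If $P$ has an integer zero, then the smoothness required exceeds a number that can be prescribed at will, without changing $d$. It is therefore undecidable whether a sub-Laplacian has the Euclidean threshold, and no algorithm approximates the optimal threshold within a constant factor. The main analytic ingredient is an optimal multiplier theorem for Grushin operators associated with foliations, valid for every degree of degeneracy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}

Let $X$ be a connected $d$-dimensional manifold with a smooth positive measure. Let $\opL=\sum_j E_j^*E_j$ be a self-adjoint sub-Laplacian on $X$, formed from finitely many smooth, bracket-generating vector fields. A theorem of Mihlin--H\"ormander type for $\opL$ is an estimate
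\begin{equation}\label{eq:mh}
\|\mm(\opL)\|_{L^1\to L^{1,\infty}}\lesssim \|\mm\|_{(s)}:=\sup_{t\ge0}\|\mm(t\,\cdot)\,\eta\|_{L^\infty_s}
\end{equation}
for bounded functions $\mm$ on $[0,\infty)$ that are continuous on $(0,\infty)$. Here $\eta\in C_c^\infty((0,\infty))$ is nonzero, and $L^\infty_s$ is the $L^\infty$ Sobolev space of order $s$. Interpolation and duality then give, for $1<p<\infty$,
\begin{equation}\label{eq:mhp}
\|\mm(\opL)\|_{L^p\to L^p}\lesssim_p\|\mm\|_{(s)}.
\end{equation}
The \emph{threshold} $\varsigma(\opL)$ is the infimum of the $s>0$ for which \eqref{eq:mh} holds.

The Euclidean Laplacian has threshold $d/2$, and so does every elliptic $\opL$ on a closed manifold \cite{SS}. For a general sub-Laplacian on a closed manifold, or a homogeneous one on a stratified group,
\begin{equation}\label{eq:general}
d/2\le\varsigma(\opL)\le Q/2,
\end{equation}
where $Q$ is the homogeneous dimension. See \cite{MMN} for the lower bound and \cite{He2,DOS} for the upper bound.

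Hebisch \cite{He1} and M\"uller and Stein \cite{MSt} found that the lower bound is attained on Heisenberg groups. Locating $\varsigma(\opL)$ within \eqref{eq:general} has been a central problem of the subject ever since. The value $d/2$ has been obtained, among other cases, on $\mathrm{SU}(2)$ \cite{CS}, on the Engel group \cite{HY}, and for several classes of Grushin operators \cite{MS,MM,CCM,DM0}. In particular, Dall'Ara and Martini \cite{DM1,DM2} obtained it for a wide class of operators $-\partial_x^2-V(x)\partial_y^2$, however high the degree of $V$. On the other hand, Yang \cite{Ya} has recently constructed a family of sub-Laplacians on a two-step group with thresholds larger than $d/2$. These thresholds are given by a formula involving a Diophantine exponent of the metric, and all rational metrics in the family have the same threshold.

These results leave room for a general formula, or at least for a criterion for the equality $\varsigma(\opL)=d/2$, when $\opL$ is specified by finitely many algebraic data. We prove that on closed manifolds there is no effective formula or criterion.

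Call $\opL$ \emph{rational} if the following hold: $X$ is a compact smooth real algebraic subset of a Euclidean space, defined over $\QQ$; the measure is the induced volume; and the components of the $E_j$ are quotients of polynomials over $\QQ$, whose denominators do not vanish on $X$. Such an operator is a finite input for an algorithm. We identify $\TT=\RR/2\pi\ZZ$ with the unit circle in $\RR^2$.

Our examples are of Grushin type. Let $\fol$ be a smooth foliation of codimension $q\ge1$ on a closed connected Riemannian manifold $Y$, and let $\Pi$ be the orthogonal projection onto $T\fol$. Set $\Delta_Y=-\Div\nabla$ and $\Delta_\fol=-\Div\Pi\nabla$. For an integer $M\ge1$, define
\begin{equation}\label{eq:grushin}
\opL_{\fol,M}=-\partial_r^2+\Delta_\fol+(\sin r)^{2M}\Delta_Y\qquad\text{on }X=\TT_r\times Y.
\end{equation}
This is a sub-Laplacian, and it is elliptic off the hypersurface $\{\sin r=0\}$.

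\begin{thm}\label{thm:main}
Let $n,K\ge1$ and $d\ge330(n+2)$ be integers. There are a closed algebraic surface $S\subseteq\RR^3$ and an integer $M$, both depending only on $K$, and an algorithm with the following property. Given $P\in\ZZ[k_1,\dots,k_n]$, it produces a rational sub-Laplacian $\opL_P$ of the form \eqref{eq:grushin} on $S\times\TT^{d-2}$ such that:
\begin{enumerate}[label=(\roman*)]
\item if $P$ has no zero in $\ZZ^n$, then $\varsigma(\opL_P)=d/2$;
\item if $P$ has a zero in $\ZZ^n$, then \eqref{eq:mhp} fails for $\opL_P$ whenever $1<p<\infty$ and $0<s<2K|1/p-1/2|$; in particular, $\varsigma(\opL_P)\ge K$.
\end{enumerate}
\end{thm}

Hilbert's tenth problem is unsolvable \cite{Ma}, even for equations in eleven integer unknowns \cite{Su}. This has the following consequences.

\begin{cor}\label{cor:main}
Fix $d\ge4290$, and consider rational sub-Laplacians $\opL$ in dimension $d$.
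\begin{enumerate}[label=(\roman*)]
\item No algorithm decides whether $\varsigma(\opL)=d/2$.
\item For each $C\ge1$, no algorithm computes a rational number in $[C^{-1}\varsigma(\opL),C\varsigma(\opL)]$.
\item For each $p\in(1,\infty)\setminus\{2\}$, no algorithm decides whether the Bochner--Riesz means $(1-t\opL)_+^d$, $t>0$, are uniformly bounded on $L^p$.
\item If ZFC is consistent, there is an $\opL$ for which the equality $\varsigma(\opL)=d/2$ is true but not provable in ZFC.
\end{enumerate}
\end{cor}

Each assertion holds already on a single manifold, for operators \eqref{eq:grushin} with $M$ and $q$ fixed. These operators share the same singular set and the same homogeneous dimension $Q=d+Mq$. Using $L^2$ Sobolev norms in \eqref{eq:mh} changes the threshold by at most $1/2$, so part (ii) holds for that threshold as well. An undecidability theorem of similar spirit, for spectral gaps of quantum spin systems, is due to Cubitt, P\'erez-Garc\'ia and Wolf \cite{CPW}.

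Part (i) of Theorem \ref{thm:main} rests on the next result. Informally, a foliation is \emph{$A$-tame} if, on a covering with polynomial volume growth, it has first integrals along long pieces of leaves, with polynomially bounded distortion. The number $A$ bounds the exponents; see Definition \ref{dfn:tame}.

\begin{thm}\label{thm:tame}
Let $\fol$ be an $A$-tame foliation of codimension $q$, and let $d=1+\dim Y$. Then, for every $M\ge1$,
\[
\varsigma(\opL_{\fol,M})\le\tfrac12\max\{d,11Aq\}.
\]
In particular, $\varsigma(\opL_{\fol,M})=d/2$ if $d\ge11Aq$.
\end{thm}

As in \cite{DM1}, the bound is independent of the degree of the coefficient. Here, however, the variables need not separate. We have not tried to optimise the numerical constants. The mechanism behind Theorem \ref{thm:main} is global, and it does not settle whether the threshold is computable on stratified groups.

\subsection{Proof strategy}

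A wave with high frequency across the leaves stays close to $\{\sin r=0\}$. There it moves freely along $\fol$, but very slowly across $\fol$ if $M$ is large. It can therefore follow one leaf for a long time, and can distinguish sheets of that leaf which are very close in $Y$. If the leaf is a $\ZZ^b$-covering of a closed surface, the wave disperses as in $\RR^b$. Since $b$ is limited by the genus and not by the dimension, this forces a large threshold.

We construct $\fol$ so that such a leaf exists exactly when $P$ has an integer zero. To do so, we first find a flow that has an orbit crossing a given slab exactly when $P$ has an integer zero. Detecting integers by periodic functions is an idea of Richardson \cite{Ri}; in our compact setting the integers appear as winding numbers. The foliation is a pullback of this flow. If no orbit crosses the slab, then no leaf can go around a hole of $S$, and $\fol$ is tame.

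The proof of Theorem \ref{thm:tame} starts from the weighted Plancherel estimates of \cite{MM,DM1}. There the weight $|y-y'|$ is handled by differentiating the functional calculus in the Fourier variable dual to $y$. No partial Fourier transform is available here, so we differentiate along flows that preserve $\fol$. We use flows that are supported in a thin tube around a leaf, and whose distortion of the quadratic form of $\opL$ is bounded independently of the width of the tube. A wave originating outside the tube is then smooth across the leaves inside it, and Sobolev's inequality gives the required $L^2$ bound for the kernel. As in \cite{JN}, we estimate the functional calculus through the unitary group generated by a resolvent.

\subsection{Structure of the paper}

Section \ref{s:tame} contains the proof of Theorem \ref{thm:tame}. The flow is constructed in Section \ref{s:flow} and the foliation in Section \ref{s:foliation}. The lower bound is proved in Section \ref{s:lower}, and Section \ref{s:conclusion} assembles the results.

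\subsection{Notation}

We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ if also $B\lesssim A$. The letter $c$ stands for small positive constants. Constants may depend on the operator, on orders of differentiation, and on the exponents $p,s,\varepsilon$. They never depend on base points or scales. We write $|E|$ for the measure of a set $E$, and $\langle t\rangle=1+|t|$. Open Riemannian balls are denoted by $B(o,\tau)$. Finally, $\chi_0$ denotes a smooth function on a Euclidean space, with values in $[0,1]$, compactly supported in the open unit ball and equal to $1$ on the ball of radius $1/2$.

\section{Grushin operators associated with tame foliations}\label{s:tame}

\subsection{Summary of the results}

In this section $\opL=\opL_{\fol,M}$. Objects lifted to a covering keep their names.

\begin{dfn}\label{dfn:tame}
Let $A\ge1$. The foliation $\fol$ is \emph{$A$-tame} if there are a Riemannian covering $\widetilde Y$ of $Y$ and $c_0\in(0,1)$ such that the following hold for all $o\in\widetilde Y$ and $\tau\ge1$, with $\mu=\tau^A$.
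\begin{enumerate}[label=(T\arabic*)]
\item $|B(o,\tau)|\lesssim\mu$.
\item There are an open neighbourhood $U\subseteq B(o,\tau)$ of $o$ and a smooth map $\Psi:U\to\RR^q$ with $\Psi(o)=0$ and $\ker d\Psi=T\fol$, such that
\[
|\nabla^k\Psi|\lesssim\mu^k\quad(k\ge1),\qquad |d\Psi(V)|\gtrsim\mu^{-1}|V|\quad(V\perp T\fol).
\]
\item For $0<\delta\le\delta_0:=c_0/\mu$, the tube $U_\delta=\{z\in U:|\Psi(z)|\le\delta\}$ is relatively closed in $B(o,\tau)$.
\end{enumerate}
\end{dfn}

Assume that $\fol$ is $A$-tame, and put $\widetilde X=\TT\times\widetilde Y$. Let $\lambda,T\ge1$, and let $F$ be an even function on $\RR$ such that, for all $j,l\ge0$,
\begin{equation}\label{eq:F}
\supp\widehat F\subseteq[-T,T],\qquad |F^{(j)}(x)|\lesssim_{j,l} T^j\bigl(1+T\dist(|x|,[1/2,1])\bigr)^{-l}.
\end{equation}
Fix $z'=(r',o)\in\widetilde X$, and let $\Kern(z)$ be the value at $(z,z')$ of the integral kernel of $F(\sqrt\opL/\lambda)$ on $\widetilde X$. Set
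\[
t=T/\lambda,\qquad\tau=10\max\{1,t\},
\]
and let $\mu,\Psi,U_\delta,\delta_0$ correspond to $o$ and $\tau$ as in Definition \ref{dfn:tame}.

\begin{prp}[Plancherel estimate off a tube]\label{prp:tube}
For all $\varepsilon>0$ and $0<\delta\le\delta_0$,
\[
\int_{\TT\times(\widetilde Y\setminus U_\delta)}|\Kern|^2\lesssim\mu^{5q}\,T^{q+\varepsilon}\,\lambda^{d-q}\,\delta^{-q}.
\]
\end{prp}

\begin{prp}[$L^1$ estimate]\label{prp:L1}
Let $D=\max\{d,11Aq\}$. For all $\varepsilon>0$,
\[
\|\Kern\|_{L^1(\widetilde X)}\lesssim T^{D/2+\varepsilon}.
\]
\end{prp}

We prove these two propositions, and then deduce Theorem \ref{thm:tame}.

\subsection{Preliminaries}

The quadratic form of $\opL$ is $\int g(du)$, where
\[
g=\partial_r\otimes\partial_r+g_\fol+(\sin r)^{2M}g_Y.
\]
Here $g_Y$ is the Riemannian cometric, and $g_\fol(du)=|\Pi\nabla u|^2$. We use three standard facts.

First, $\opL$ is essentially self-adjoint on $X$ and on $\widetilde X$, and its wave equation has unit propagation speed for the control distance \cite{Me,CM}. Along a subunit curve, the speed in $\widetilde Y$ is at most $\sqrt2$, and
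\begin{equation}\label{eq:speed}
|\dot r|\le1,\qquad|\dot\Psi|\lesssim|\sin r|^M|d\Psi|.
\end{equation}
In particular, $\Kern$ is supported in $\TT\times B(o,2t)$.

Second, let $E$ be $\partial_r$ or a smooth vector field tangent to $\fol$, defined on a coordinate patch $O$. By the estimates of Rothschild and Stein \cite{RS}, for $O'\Subset O$ and even $k$,
\begin{equation}\label{eq:RS}
\|E^ku\|_{L^2(O')}\lesssim\sum_{j\le k/2}\|\opL^ju\|_{L^2(O)}.
\end{equation}

Third, $X$ is doubling for the control distance, and the heat kernel satisfies Gaussian bounds \cite{NSW,JS}. By \cite{NSW}, the control ball with centre $(r,y)$ and radius $\rho\le1$ has measure comparable to $\rho^d(|\sin r|+\rho)^{Mq}$. It follows that
\begin{equation}\label{eq:planch}
\int_{\widetilde X}|\Kern|^2\lesssim\lambda^{d-q}\delta_1^{-q},\qquad
\delta_1:=\min\{\delta_0,\lambda^{-1}(|\sin r'|+\lambda^{-1})^M\}.
\end{equation}
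Indeed, for large $k$, the integral is bounded by a multiple of the diagonal value at $z'$ of the kernel of
\[
(1+\lambda^{-2}\opL)^{-k}=\frac1{(k-1)!}\int_0^\infty\rho^{k-1}e^{-\rho}e^{-\rho\opL/\lambda^2}\,d\rho,
\]
and the heat kernel of $\widetilde X$ is dominated by that of $X$.

\subsection{Transverse coordinates}

From a fixed finite foliated atlas of $Y$ we obtain a chart $(\zeta,\psi)\in\RR^{d-1-q}\times\RR^q$ centred at $o$, of uniform size, whose plaques are the level sets of $\psi$.

\begin{lem}\label{lem:coord}
There are vector fields $V_1,\dots,V_q$ on $U$ such that $V_i\Psi_j=\delta_{ij}$ and $|\nabla^kV_i|\lesssim\mu^{3k+1}$ for $k\ge0$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item On a neighbourhood of $o$, the functions $(\zeta,\Psi)$ are coordinates, with range $\{|\zeta|<c,\ |\Psi|<c\mu^{-4}\}$. In these coordinates $V_i=\partial_{\Psi_i}$, the fields $\partial_{\zeta_j}$ are those of the chart $(\zeta,\psi)$, and $d\zeta\,d\Psi\lesssim\mu^q\,d\mathrm{vol}$.
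\item $|U_\delta\cap B(o,\tau-1)|\lesssim\mu^{4q+1}\delta^q$ for $0<\delta\le\delta_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Using a fixed cutoff, choose a complement to $T\fol$ which is spanned by the $\partial_{\psi_i}$ on a neighbourhood of $o$ of uniform size, and equals $T\fol^\perp$ outside the chart. Let $V_i$ be the section of this complement with $V_i\Psi_j=\delta_{ij}$. In uniformly smooth local frames of the complement, $d\Psi$ is a matrix $H$ with $|H^{-1}|\lesssim\mu$ and $|\nabla^kH|\lesssim\mu^{k+1}$. Differentiating $H^{-1}$ gives the bounds for $V_i$.

Consider a radial segment from $o$ in the box $\{|\zeta|<c,\ |\psi|<c\mu^{-3}\}$. As long as it stays in $U$, we have $|\Psi|<\delta_0$ on it, provided $c$ is small. By (T3), it cannot leave $U$. So $\Psi$ is defined on the box, and there it depends only on $\psi$. Since $|(D_\psi\Psi)^{-1}|\lesssim\mu$ and $|D_\psi^2\Psi|\lesssim\mu^2$, part (i) follows from the inverse function theorem, after decreasing $c$.

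If $\delta\ge c\mu^{-4}$, part (ii) follows from (T1). Otherwise, let $a\in\RR^q$ with $|a|\le c\mu^{-4}$. By (T3), the time-one map of $\sum_i a_iV_i$ is defined on $U_\delta\cap B(o,\tau-1)$. It has Jacobian $\simeq1$, takes values in $U$, and adds $a$ to $\Psi$. A maximal $3\delta$-separated set of such $a$ gives $\gtrsim(\mu^4\delta)^{-q}$ disjoint images, and we apply (T1) to their union.
\end{proof}

\subsection{The Plancherel estimate off a tube}

We now prove Proposition \ref{prp:tube}. Let $f$ be smooth and compactly supported in $\TT\times(B(o,2t)\setminus U_\delta)$, with $\|f\|_2=1$. Set $u=F(\sqrt\opL/\lambda)f$. By duality, it suffices to show that
\begin{equation}\label{eq:dual}
|u(z')|^2\lesssim\mu^{5q}T^{q+\varepsilon}\lambda^{d-q}\delta^{-q}.
\end{equation}

\emph{Step 1: a deformation of $\opL$.}
Fix $i$, and let
\[
Z=\delta\,\chi_0(\Psi/\delta)\,V_i.
\]
By (T3), $Z$ extends by zero to a smooth vector field on $B(o,\tau)$. Its flow $\phi_h$ is defined on $B(o,\tau-1)$ for small $|h|$, and we let it act trivially on $r$. We shall only differentiate at $h=0$, so the size of the range of $h$ is immaterial. On $U$, the map $\Psi\circ\phi_h$ is a function of $\Psi$. Hence $\phi_h$ preserves $\fol$. Moreover $f\circ\phi_h=f$.

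With $\ell_0=\delta\mu^{-3}\le1$, we have $|\nabla^kZ|\lesssim\mu^4\ell_0^{1-k}$ for $k\ge0$. Let $\Gamma$ be a smooth tensor field or density lifted from $Y$. In coordinates, its $j$th Lie derivative along $Z$ is a sum of products of a derivative of $\Gamma$ and $j$ factors $\partial^{k_1}Z,\dots,\partial^{k_j}Z$, where $k_1+\dots+k_j\le j$. Therefore
\begin{equation}\label{eq:lie}
\bigl|\partial_h^j|_{h=0}\,\phi_h^*\Gamma\bigr|\lesssim\mu^{4j}.
\end{equation}

Choose $\chi\in C_c^\infty(B(o,\tau-1))$ with $0\le\chi\le1$ and $\chi=1$ on $B(o,\tau-2)$. Set
\[
g_h=g+\chi\,(\phi_h^*g-g),\qquad J_h=1+\chi\,(\operatorname{Jac}\phi_h-1).
\]
As $\phi_h$ preserves $\fol$, the tensor $\phi_h^*g_\fol$ and its $h$-derivatives are sections of the symmetric square of $T\fol$. As a quadratic form, any such section is bounded by its pointwise norm times $g_\fol$. Also, $\phi_h$ does not affect the coefficient $(\sin r)^{2M}$. Thus $g_h\simeq g$ for small $h$, and \eqref{eq:lie} yields
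\begin{equation}\label{eq:formbound}
|\partial_h^jg_h|\lesssim\mu^{4j}g,\qquad|\partial_h^jJ_h|\lesssim\mu^{4j}\qquad\text{at }h=0,
\end{equation}
the first inequality being one between quadratic forms.

Let $\opL_h$ be the self-adjoint operator on $L^2(J_h\,dz)$ defined by the closure of the form $\int g_h(dw)J_h$. For $|t'|\le t$, the function $\cos(t'\sqrt\opL)f$ is smooth and supported in $\TT\times B(o,4t)$. For small $h$, its composition with $\phi_h$ is supported in $\TT\times B(o,5t)$, where $\chi=1$. So this composition solves the wave equation for $\opL_h$ with data $(f,0)$. By uniqueness and Fourier inversion,
\begin{equation}\label{eq:conj}
u\circ\phi_h=F(\sqrt{\opL_h}/\lambda)f.
\end{equation}

\emph{Step 2: differentiation of the functional calculus.}
Let $\mathcal V$ be the common form domain of the $\opL_h$, with squared norm $\int(|w|^2+\lambda^{-2}g(dw))$, so that $\mathcal V\subseteq L^2(dz)\subseteq\mathcal V^*$. Let $B_h:\mathcal V\to\mathcal V^*$ be the operator given by the form $\int(|w|^2+\lambda^{-2}g_h(dw))J_h$. It depends smoothly on $h$, and $B_0$ is an isometric isomorphism. The operator
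\[
R_h=J_h^{1/2}B_h^{-1}J_h^{1/2}=J_h^{1/2}(1+\lambda^{-2}\opL_h)^{-1}J_h^{-1/2}
\]
is self-adjoint on $L^2(dz)$, with spectrum in $[0,1]$. By \eqref{eq:formbound}, the $j$th derivatives of $B_h$, $B_h^{-1}$ and $R_h$ at $h=0$ have norm $\lesssim\mu^{4j}$. Repeated use of Duhamel's formula gives
\[
\bigl\|\partial_h^j|_{h=0}\,e^{i\omega R_h}\bigr\|\lesssim\mu^{4j}\langle\omega\rangle^j\qquad(\omega\in\RR).
\]

Define $\widetilde F(\rho)=F(\sqrt{1/\rho-1})$ for $0<\rho\le1$. The function $F$ is even. By \eqref{eq:F}, its derivatives are $O(1)$ on $[-1/4,1/4]$ and decay rapidly at infinity. So, for each $k$, the function $\widetilde F$ has an extension supported in $[-1,2]$ with $C^{k+1}$ norm $\lesssim T^{k+1}$. By the Cauchy--Schwarz inequality, the Fourier transform of this extension has norm $\lesssim T^{k+1}$ in $L^1(\langle\omega\rangle^kd\omega)$. Now
\[
F(\sqrt{\opL_h}/\lambda)=J_h^{-1/2}\widetilde F(R_h)J_h^{1/2}.
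\]
We write $\widetilde F(R_h)$ as an integral of the operators $e^{i\omega R_h}$, and differentiate \eqref{eq:conj} $k$ times at $h=0$. The result is
\begin{equation}\label{eq:Zk}
\|Z^ku\|_2\lesssim\mu^{4k}T^{k+1}.
\end{equation}

\emph{Step 3: Sobolev's inequality.}
Take an even integer $k>\max\{d,q/\varepsilon\}$, and put $\ell=\delta\mu^{-4}T^{-1-1/k}$. In the coordinates of Lemma \ref{lem:coord}, consider the box
\[
|r-r'|<c/\lambda,\qquad|\zeta_j|<c/\lambda,\qquad|\Psi_i|<c\ell.
\]
On it, $Z=\delta\partial_{\Psi_i}$. The spectral theorem gives $\|\opL^ju\|_2\lesssim\lambda^{2j}$. So, by \eqref{eq:RS} and \eqref{eq:Zk}, all of
\[
u,\qquad(\lambda^{-1}\partial_r)^ku,\qquad(\lambda^{-1}\partial_{\zeta_j})^ku,\qquad(\ell\partial_{\Psi_i})^ku
\]
have $L^2$ norm $\lesssim1$ on the box, with respect to the Riemannian measure.

On the cube $(-1,1)^d$ we have $|w(0)|\lesssim\|w\|_2+\sum_j\|\partial_j^kw\|_2$. To see this, bound the lower pure derivatives by interpolation in one variable, multiply $w$ by a cutoff, and take the Fourier transform. Rescaling the box to the cube, we find
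\[
|u(z')|^2\lesssim\lambda^{d-q}\ell^{-q}\mu^q=\mu^{5q}T^{q+q/k}\lambda^{d-q}\delta^{-q}.
\]
This proves \eqref{eq:dual}, and hence Proposition \ref{prp:tube}.

\subsection{Summation over tubes}

Next we prove Proposition \ref{prp:L1}. Let $J\ge0$ be the least integer with $2^{-J}\delta_0\le\delta_1$. Split $\widetilde Y$ into the complement of $U_{\delta_0}$, the shells $U_{2\delta}\setminus U_\delta$ with $\delta=2^{-j}\delta_0$ and $1\le j\le J$, and the tube $U_{2^{-J}\delta_0}$. On the product of $\TT$ with each piece we apply the Cauchy--Schwarz inequality. The $L^2$ norm of $\Kern$ is bounded by \eqref{eq:planch} on the last piece, and by Proposition \ref{prp:tube} on the others.

Suppose first that $t\le c$, with $c$ small. Then $\mu\simeq1$. By \eqref{eq:speed}, the support of $\Kern$ lies over the coordinate neighbourhood of Lemma \ref{lem:coord} and over $U_{\delta_0}$, and on it
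\[
|r-r'|+|\zeta|\lesssim t,\qquad|\Psi|\lesssim t(|\sin r'|+t)^M\lesssim T^{M+1}\delta_1.
\]
So the support meets $O(\log(2T))$ pieces, and it meets the piece of width $\delta$ in a set of measure $\lesssim t^{d-q}\delta^q$. The squared $L^1$ norm on each piece is therefore $\lesssim T^{q+\varepsilon}(\lambda t)^{d-q}=T^{d+\varepsilon}$.

Suppose now that $t\ge c$. Then $\mu\simeq t^A$, and the number of pieces is $\lesssim\log(2\lambda)\lesssim\log(2T)$. We bound their measures within $B(o,2t)$ by Lemma \ref{lem:coord}(ii), or by (T1) for the outermost piece. The squared $L^1$ norm on each piece is then
\[
\lesssim\mu^{9q+1}T^{q+\varepsilon}\lambda^{d-q}\simeq T^{d+\varepsilon}\,t^{A(9q+1)+q-d}\lesssim T^{D+\varepsilon},
\]
because $c\le t\le T$ and $A(9q+1)+q\le11Aq$. In both cases, summing over the pieces proves Proposition \ref{prp:L1}.

\subsection{Proof of Theorem \ref{thm:tame}}

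We use \cite[Theorem 2.1]{DM1}. For an operator with Gaussian heat kernel bounds on a doubling space, it gives $\varsigma(\opL)\le D/2$ as soon as
\begin{equation}\label{eq:L1goal}
\sup_{\lambda>0}\|\mm(\lambda^{-2}\opL)\|_{L^1\to L^1}\lesssim\|\mm\|_{L^\infty_s}
\end{equation}
for all $s>D/2$ and all continuous $\mm$ supported in $[1/4,1]$.

For $\lambda\le1$, only finitely many eigenfunctions on $X$ are involved, and the bound is clear. Let $\lambda\ge1$ and $\|\mm\|_{L^\infty_s}=1$. Take an inhomogeneous Littlewood--Paley decomposition $\mm(x^2)=\sum_{k\ge0}F_k(x)$, with $F_k$ even and $\supp\widehat F_k\subseteq[-2^k,2^k]$. For all $j$ and $l$,
\[
|F_k^{(j)}(x)|\lesssim2^{kj}\min\bigl\{2^{-ks},\,(1+2^k\dist(|x|,[1/2,1]))^{-l}\bigr\}.
\]
Fix $s'\in(D/2,s)$. A geometric mean of the two bounds shows that $2^{ks'}F_k$ satisfies \eqref{eq:F} with $T=2^k$, uniformly in $k$.

By finite propagation speed, the kernel of $F_k(\sqrt\opL/\lambda)$ on $X$ is obtained by summing the kernel on $\widetilde X$ over the fibres of the covering. So Proposition \ref{prp:L1} gives
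\[
\|F_k(\sqrt\opL/\lambda)\|_{L^1(X)\to L^1(X)}\lesssim2^{k(D/2+\varepsilon-s')}.
\]
For small $\varepsilon$ this is summable in $k$, which proves \eqref{eq:L1goal}. The last assertion of the theorem follows from \eqref{eq:general}.

\section{A flow that detects integer zeros}\label{s:flow}

\subsection{Summary of the results}

Let $P\in\ZZ[k_1,\dots,k_n]$. Let $\nu,H\ge1$ be integers bounding, respectively, the degree of $P$ and the sum of the moduli of its coefficients. Set $\gamma=4^{-\nu}H^{-1}$. On
\[
W=\RR\times\TT^{n+1}\times\TT^n,
\]
with coordinates $w=(x,\alpha_0,\dots,\alpha_n,\theta_1,\dots,\theta_n)$, define
\[
\kappa=\sin^2\alpha_0,\qquad\sigma=(\sin\alpha_1,\dots,\sin\alpha_n),\qquad\widetilde P=H^{-1}\kappa^\nu P(\sigma/\kappa).
\]
Then $\widetilde P$ is a polynomial in $(\kappa,\sigma)$, and $|\widetilde P|\le1$. Further, set
\begin{align*}
a&=x^2+\kappa^2(1-x^2)^2,\\
G&=(1-x^2)^2+\frac1{100n}\Bigl(\gamma^2\kappa^{2\nu}-\widetilde P^2-\sum_{j=1}^n(1-\cos\theta_j)\Bigr),
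\end{align*}
and consider the vector fields
\[
\xi_0=a\,\partial_x+2(1+x^2)\sum_{j=1}^n\sigma_j\partial_{\theta_j},\qquad\xi=G^2\xi_0.
\]

These formulas will only be needed for $|x|\le R$, where $R>3$ is fixed in Section \ref{s:foliation}. To obtain a complete flow, replace $x$ in all coefficients by a smooth nondecreasing function of $x$, equal to $x$ on $[-R,R]$ and locally constant for $|x|\ge R+1$. Let $\varphi_t$ be the flow of $\xi$. Along its orbits the $\alpha_j$ are constant and $x$ is nondecreasing. Moreover,
\begin{equation}\label{eq:outer}
G>0\quad\text{and}\quad dx(\xi)>0\qquad\text{for }|x|\ge2.
\end{equation}

\begin{prp}[Crossing orbits]\label{prp:cross}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If an orbit of $\xi$ meets both $\{x\le-2\}$ and $\{x\ge2\}$, then $P$ has a zero in $\ZZ^n$.
\item Suppose that $P$ has a zero in $\ZZ^n$. For every sufficiently small $\kappa_*>0$, there is an orbit of $\xi$ on which $\kappa=\kappa_*$, $dx(\xi)>0$, and $x$ takes every value in $[-R,R]$.
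\end{enumerate}
\end{prp}

\begin{prp}[Derivative bounds]\label{prp:deriv}
For all $k\ge1$ and $t\in\RR$,
\[
\sup_W|D^k\varphi_t|\lesssim\langle t\rangle^{15k-8}.
\]
\end{prp}

The exponents here do not depend on $P$. This is what allows us to fix the dimension in Theorem \ref{thm:main}.

\subsection{Crossing orbits}

We prove Proposition \ref{prp:cross}. An orbit of $\xi_0$ with $\kappa>0$ is a graph over the $x$-axis, on which $d\theta_j/dx=2\sigma_j(1+x^2)/a$ for $|x|\le R$. The substitution $u=x/(1-x^2)$ gives
\begin{equation}\label{eq:winding}
\theta_j|_{x=1}-\theta_j|_{x=-1}=2\sigma_j\int_\RR\frac{du}{u^2+\kappa^2}=\frac{2\pi\sigma_j}{\kappa}.
\end{equation}

Consider an orbit as in (i). On it $\kappa>0$, since the set $\{\kappa=0,\ x=0\}$ is invariant. The zeros of $G$ are fixed points, so $G$ does not vanish on the orbit. By \eqref{eq:outer}, $G$ is positive there. Evaluating $G$ at $x=\pm1$, we find
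\[
|\widetilde P|<\gamma\kappa^\nu,\qquad\dist(\theta_j|_{x=\pm1},2\pi\ZZ)<\pi\gamma\kappa^\nu.
\]
Thus $|P(\sigma/\kappa)|<H\gamma$, and by \eqref{eq:winding} there is $k\in\ZZ^n$ with $|k_j-\sigma_j/\kappa|<\gamma\kappa^\nu$ for all $j$. Both $k$ and $\sigma/\kappa$ lie in $[-2/\kappa,2/\kappa]^n$. By the mean value theorem,
\[
|P(k)|\le H\gamma+H\nu(2/\kappa)^{\nu-1}\gamma\kappa^\nu\le4^{-\nu}(1+\nu2^{\nu-1})<1.
\]
So $P(k)=0$, which proves (i).

For (ii), let $P(k)=0$, and let $\kappa_*\in(0,1)$ satisfy $\kappa_*|k_j|\le1$ for all $j$. Choose the $\alpha_j$ so that $\kappa=\kappa_*$ and $\sigma=\kappa_*k$. Then $\widetilde P=0$. Take the orbit of $\xi_0$ with $\theta=0$ at $x=-1$. By \eqref{eq:winding}, $\theta=0$ in $\TT^n$ at $x=1$ as well.

For $1/2\le|x|\le2$ we have $|d\theta_j/dx|\le10$, and hence
\[
1-\cos\theta_j\le50(1-|x|)^2\le50(1-x^2)^2.
\]
For the other $x\in[-R,R]$, the last expression exceeds $2$, so it still bounds $1-\cos\theta_j$. Therefore $G\ge\gamma^2\kappa_*^{2\nu}/(100n)>0$ along the orbit. It is thus an orbit of $\xi$ with the required properties.

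\subsection{Derivative bounds}

\begin{lem}\label{lem:timechange}
Let $V$ be a smooth vector field and $\Phi\ge0$ a smooth function on $W$, both bounded together with their derivatives. Assume that $\sqrt\Phi$ is Lipschitz. If $|D\exp(tV)|\lesssim\langle t\rangle^l$ for some $l\ge0$, then $|D\exp(t\Phi V)|\lesssim\langle t\rangle^{l+3}$.
\end{lem}

\begin{proof}
We have $\exp(t\Phi V)w=\exp(\rho V)w$, where $\rho=\rho(t,w)$ solves
\[
\partial_t\rho=\Phi(\exp(\rho V)w),\qquad\rho(0,w)=0.
\]
In particular $|\rho|\lesssim|t|$. Differentiation in $w$ gives
\[
\partial_tD\rho=(V\Phi)\,D\rho+O(\langle t\rangle^l),
\]
where $V\Phi$ is evaluated along the orbit.

We claim that the propagator of this linear equation, from time $t'$ to time $t$, is $O(\langle t-t'\rangle^2)$. If $\Phi(w)=0$, then $w$ is fixed and $V\Phi(w)=0$, so the propagator is $1$. Otherwise, let $\Phi(t)>0$ be the value of $\Phi$ along the orbit. Since $\dot\Phi=\Phi\,V\Phi$, the propagator is $\Phi(t)/\Phi(t')$. Moreover $|\partial_t\Phi^{-1/2}|=|V\sqrt\Phi|\lesssim1$. Hence
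\[
(\Phi(t)/\Phi(t'))^{1/2}\le1+C\,\Phi(t)^{1/2}|t-t'|,
\]
which proves the claim.

It follows that $|D\rho|\lesssim\langle t\rangle^{l+3}$, and the chain rule completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:deriv}]
By Lemma \ref{lem:timechange} with $V=\partial_x$ and $\Phi=a$, the differential of the flow of $a\partial_x$ is $O(\langle t\rangle^3)$. The flow of $\xi_0$ has the same $(x,\alpha)$-components. Its $\theta$-components are obtained by integrating smooth functions of these in time. So its differential is $O(\langle t\rangle^4)$. A second application of the lemma, with $V=\xi_0$ and $\Phi=G^2$, gives $|D\varphi_t|\lesssim\langle t\rangle^7$.

For $k\ge2$, the derivative $D^k\varphi_t$ solves the linearised equation with zero initial value. The forcing terms have the form
\[
D^j\xi\,(D^{k_1}\varphi_t,\dots,D^{k_j}\varphi_t),\qquad j\ge2,\quad k_1+\dots+k_j=k.
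\]
By induction they are $O(\langle t\rangle^{15k-16})$. Duhamel's formula contributes a further factor $\langle t\rangle^8$.
\end{proof}

\section{The foliations}\label{s:foliation}

\subsection{Summary of the results}

Let $n,K,d$ be as in Theorem \ref{thm:main}. Set
\[
b=8K+1,\qquad M=2b+8,\qquad R=7b+4,
\]
and let $S\subseteq\RR^3$ be the surface
\[
x_3^2=(R^2-x^2-x_2^2)\prod_{j=1}^b\bigl(x^2+(x_2-7j)^2-9\bigr).
\]
It is smooth, closed and connected, being the double of a disc with $b$ disjoint circular holes. The critical values of $x$ on $S$ are $\pm3$ and $\pm R$.

The multivalued functions $\vartheta_j=\arg(x+i(x_2-7j))$ define smooth closed forms $\beta_j=d\vartheta_j$ on $S$, whose coefficients are rational functions over $\QQ$. The periods of $(\beta_1,\dots,\beta_b)$ form the lattice $2\pi\ZZ^b$, as one sees by going around the holes. On $S\cap\{x>-3\}$, however, every $\vartheta_j$ has a bounded smooth branch, because this set misses $\{x\le0,\ x_2=7j\}$. By symmetry, the same is true on $S\cap\{x<3\}$.

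Define
\[
Y_1=S\times\TT^{n+1}_\alpha\times\TT^n_\theta\times\TT_v\times\TT_{y_1},\qquad
Y=Y_1\times\TT_{y_2}\times\TT^{d-2n-7},
\]
with the product metrics. Then $\dim Y=d-1$. We regard $w=(x,\alpha,\theta)$ as a map from $Y$ to $W$. Consider on $Y$ the $q=2n+4$ one-forms
\begin{equation}\label{eq:forms}
dw-\xi(w)\,dv,\qquad dy_1-\sum_{j=1}^b\kappa^j\beta_j,\qquad dy_2,
\end{equation}
where the first expression has $2n+2$ components.

\begin{prp}\label{prp:fol}
The common kernel of the forms \eqref{eq:forms} is the tangent bundle of a foliation $\fol_P$ of codimension $q$. The operator $\opL_P:=\opL_{\fol_P,M}$ is a rational sub-Laplacian, which can be computed from $P$.
\end{prp}

\begin{prp}\label{prp:istame}
If $P$ has no zero in $\ZZ^n$, then $\fol_P$ is $15$-tame.
\end{prp}

\subsection{First integrals}

We prove Proposition \ref{prp:fol}. The form $dx-dx(\xi)\,dv$ vanishes nowhere. Indeed, $dx\ne0$ on $S$ where $|x|<3$, and $dx(\xi)>0$ where $|x|\ge2$. Each of the other forms in \eqref{eq:forms} contains the differential of a coordinate that occurs in none of the remaining ones. So the forms are everywhere independent.

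For $v'\in\RR$, and any local branches of $v$ and of the $\vartheta_j$, define a map into $W\times\TT^2$ by
\begin{equation}\label{eq:Xi}
\Xi=\Bigl(\varphi_{v'-v}(w),\ y_1-\sum_{j=1}^b\kappa^j\vartheta_j,\ y_2\Bigr).
\end{equation}
The differentials of its first two components are
\begin{equation}\label{eq:dXi}
D\varphi_{v'-v}\,(dw-\xi\,dv),\qquad
\Bigl(dy_1-\sum_j\kappa^j\beta_j\Bigr)-\Bigl(\sum_jj\kappa^{j-1}\vartheta_j\Bigr)\sin(2\alpha_0)\,d\alpha_0.
\end{equation}
The form $d\alpha_0$ is a component of $dw-\xi\,dv$. Thus $d\Xi$ is obtained from \eqref{eq:forms} by an invertible block triangular matrix, and the common kernel is integrable.

Let $e_j$ be the standard basis of the Euclidean space containing $Y$. Let $\Pi_Y$ and $\Pi$ be the orthogonal projections of this space onto $TY$ and $T\fol_P$. By Cramer's rule, their entries are computable rational functions over $\QQ$, with denominators that do not vanish on $Y$. Finally, $\opL_P=\sum E^*E$, where $E$ runs over the bracket-generating fields $\partial_r$, $\Pi e_j$ and $(\sin r)^M\Pi_Ye_j$.

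\subsection{Tameness}

We prove Proposition \ref{prp:istame}. Let $\widetilde Y$ be the covering on which $v$ is real-valued. Then $|B(o,\tau)|\lesssim\tau$, so (T1) holds.

Fix $o\in\widetilde Y$ and $\tau\ge1$. By Proposition \ref{prp:cross}(i), the orbit of $w(o)$ lies in $\{x>-2\}$ or in $\{x<2\}$. The two cases are treated in the same way, so assume the former. Define $\Xi$ on $B(o,\tau)\cap\{x>-3\}$ by \eqref{eq:Xi}, using $v'=v(o)$ and the bounded branches of the $\vartheta_j$. Let
\[
U=\{z\in B(o,\tau):x(z)>-3,\ \dist(\Xi(z),\Xi(o))<c\tau^{-7}\}.
\]
For small $c$, we can regard $\Psi=\Xi-\Xi(o)$ as a map from $U$ to $\RR^q$.

On $B(o,\tau)$ we have $|v-v'|<\tau$. So Proposition \ref{prp:deriv} and the equation $\partial_t\varphi_t=\xi\circ\varphi_t$ give $|\nabla^k\Psi|\lesssim\tau^{15k}$. The inverse of the block triangular matrix in \eqref{eq:dXi} has norm $O(\tau^7)$, and the forms \eqref{eq:forms} are uniformly independent. This proves (T2).

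If $z\in U$, then $\varphi_{v'-v(z)}(w(z))$ is within $c\tau^{-7}$ of $w(o)$. The map $\varphi_{v(z)-v'}$ has Lipschitz constant $O(\tau^7)$. Hence, for small $c$, the point $w(z)$ is within $1/2$ of the orbit of $w(o)$. So $x>-5/2$ on $U$. Consequently, for $\delta<c\tau^{-7}$,
\[
U_\delta=\{z\in B(o,\tau):x(z)\ge-5/2,\ \dist(\Xi(z),\Xi(o))\le\delta\}.
\]
This set is relatively closed in $B(o,\tau)$, which proves (T3).

\section{The lower bound}\label{s:lower}

\subsection{Summary of the results}

For large integers $N$, let
\[
\mm_N(\lambda)=e^{-iN\lambda}\chi_0(\lambda/N^3).
\]
By interpolation between integer orders, $\|\mm_N\|_{(s)}\lesssim N^{4s}$ for all $s>0$.

\begin{prp}\label{prp:lower}
If $P$ has a zero in $\ZZ^n$, then, for $1<p<\infty$ and all large $N$,
\[
\|\mm_N(\opL_P)\|_{L^p\to L^p}\gtrsim N^{8K|1/p-1/2|}.
\]
\end{prp}

To prove this, we construct an approximate solution of the Schr\"odinger equation that is concentrated near one leaf.

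\subsection{Coordinates near a leaf}

Take an orbit as in Proposition \ref{prp:cross}(ii), with $\kappa_*$ a small positive rational multiple of $2^{1/(b+1)}$. Then $1,\kappa_*,\dots,\kappa_*^b$ is a basis of a number field of degree $b+1$. Taking field norms gives Liouville's inequality
\begin{equation}\label{eq:liouville}
\dist\Bigl(\sum_{j=1}^bm_j\kappa_*^j,\ZZ\Bigr)\gtrsim|m|^{-b}\qquad(m\in\ZZ^b\setminus\{0\}).
\end{equation}

Lift this orbit to an orbit of $\xi+\partial_v$ on $W\times\TT_v$. The nearby orbits are graphs over $x\in[-R,R]$. Parametrise them by the displacement $\omega\in\RR^{2n+2}$ of $(\alpha,\theta,v)$ at $x=0$, with $|\omega|<c$, and write them as
\[
(\alpha,\theta,v)=\Gamma(x,\omega).
\]
The map $\Gamma$ is smooth, and each $\Gamma(x,\cdot)$ is a diffeomorphism onto its image. On each orbit $\kappa$ has a constant value $\kappa(\omega)=\kappa_*+O(|\omega|)$.

Let $\widehat S\to S$ be the connected $\ZZ^b$-covering on which $\vartheta=(\vartheta_1,\dots,\vartheta_b)$ is single-valued. The deck transformation $m\in\ZZ^b$ adds $2\pi m$ to $\vartheta$. For $\hat z\in\widehat S$ lying over $z\in S$, and $\psi\in\RR$, define
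\[
\iota(\hat z,\omega,\psi)=\Bigl(z,\ \Gamma(x(z),\omega),\ \psi+\sum_{j=1}^b\kappa(\omega)^j\vartheta_j(\hat z)\Bigr)\in Y_1.
\]
This is a local diffeomorphism. It maps the slices $\widehat S\times\{(\omega,\psi)\}$ to leaves of the foliation $\fol_1$ of $Y_1$ defined by \eqref{eq:forms} without $dy_2$.

In the coordinates $(\hat z,\omega,\psi)$, the volume density and the metric on the leaves are smooth functions of $(z,\omega)$ alone. So $\Delta_{\fol_1}$ acts on each slice as the lift of an elliptic operator $\opD_\omega$ on $S$. This operator is the Laplacian of a Riemannian metric and a positive density, both depending smoothly on $\omega$. Note also that the first and second derivatives of the local inverses of $\iota$ are $O(1+|\vartheta|)$.

Set $\delta=N^{-b-2}$. For every fixed $C$ and large $N$, the map $\iota$ is injective on
\begin{equation}\label{eq:region}
\{|\vartheta|\le CN,\ |\omega|\le\delta,\ |\psi|\le\delta\}.
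\end{equation}
Indeed, two points of this set with the same image have the same $z$ and $\omega$. Their components in $\widehat S$ differ by some $m\in\ZZ^b$ with $|m|\lesssim N$. Comparison of the coordinates $y_1$ shows that the left-hand side of \eqref{eq:liouville} is $O(N\delta)=O(N^{-b-1})$. So $m=0$, and the two points coincide.

\subsection{Bloch waves}

For $\phi\in\RR^b$, the operator $e^{-i\phi\cdot\vartheta}\opD_0e^{i\phi\cdot\vartheta}$ descends to $S$, and it depends analytically on $\phi$. For small $\phi$, its lowest eigenvalue $E(\phi)$ is simple. It has a normalised eigenfunction $e_\phi(z)$ that is smooth in $(\phi,z)$. As in \cite{KS}, second-order perturbation theory gives
\[
E(\phi)=\frac1{|S|}\min_{h\in C^\infty(S;\RR)}\int_S\Bigl|dh+\sum_j\phi_j\beta_j\Bigr|^2+O(|\phi|^3),
\]
where the metric and the measure are those of $\opD_0$. The classes of the $\beta_j$ are linearly independent in cohomology. So the Hessian of $E$ is positive definite near $0$.

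Fix a nonzero smooth function $\chi_1$ supported in a small ball around $0$, and set
\[
w_t(\hat z)=\int_{\RR^b}e^{i\phi\cdot\vartheta(\hat z)-itE(\phi)}e_\phi(z)\chi_1(\phi)\,d\phi.
\]
Then $(\partial_t+i\opD_0)w_t=0$ on $\widehat S$. Parseval's identity on the fibres of $\widehat S\to S$, and the method of stationary phase, give
\begin{equation}\label{eq:bloch}
\|w_t\|_2\simeq1,\qquad\|w_t\|_{H^2}\lesssim1,\qquad\|w_t\|_\infty\lesssim\langle t\rangle^{-b/2}.
\end{equation}
Let $C_1$ be a large constant. By integration by parts, $w_t$ and its derivatives are $O(|\vartheta|^{-l})$ for every $l$ in the region $|\vartheta|\ge C_1\langle t\rangle$. In particular, $w_0\in L^1(\widehat S)$.

Define
\[
\widetilde w_t=\chi_0(\vartheta/(4C_1N))\,w_t\qquad(0\le t\le N).
\]
For large $N$, these functions also satisfy \eqref{eq:bloch}, and
\begin{equation}\label{eq:trunc}
\|(\partial_t+i\opD_0)\widetilde w_t\|_2\lesssim N^{-2}.
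\end{equation}

\subsection{An approximate solution}

As $\iota$ is injective on \eqref{eq:region}, the formula
\[
h_t=\delta^{-(2n+3)/2}\chi_0\bigl((\omega,\psi)/\delta\bigr)\,\widetilde w_t(\hat z)
\]
defines smooth functions on $Y_1$, with $\|h_t\|_2\simeq1$. On their supports, the coefficients of $\opD_\omega-\opD_0$ are $O(\delta)$. So \eqref{eq:bloch}, \eqref{eq:trunc} and the bounds for the local inverses of $\iota$ give
\begin{equation}\label{eq:h}
\begin{gathered}
\|(\partial_t+i\Delta_{\fol_1})h_t\|_2\lesssim N^{-2},\qquad\|\Delta_{\fol_1}h_t\|_2\lesssim1,\\
\|\Delta_{Y_1}h_t\|_2\lesssim N^2\delta^{-2}=N^{M-2}.
\end{gathered}
\end{equation}

Let $u(r)$ be a normalised ground state of $-\partial_r^2+N^{2M+2}(\sin r)^{2M}$ on $\TT$, with eigenvalue $\Lambda$. Testing with $\chi_0(Nr)$ shows that $\Lambda\lesssim N^2$. Hence
\begin{equation}\label{eq:ground}
\|(\sin r)^{2M}u\|_2\le\|(\sin r)^Mu\|_2\lesssim N^{-M},\qquad\|u\|_\infty^2\lesssim1+\|u'\|_2\lesssim N.
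\end{equation}
On $X=\TT\times Y$, define
\[
f_t=u(r)\,e^{iN^{M+1}y_2}\,h_t,
\]
a function that is constant on the last torus factor of $Y$. Then
\[
\opL_Pf_t=\Lambda f_t+\Delta_{\fol_1}f_t+(\sin r)^{2M}\Delta_{Y_1}f_t.
\]
By \eqref{eq:h} and \eqref{eq:ground}, for $0\le t\le N$,
\[
\|(\partial_t+i(\opL_P-\Lambda))f_t\|_2\lesssim N^{-2},\qquad\|\opL_Pf_0\|_2\lesssim N^2.
\]
The first bound and Duhamel's formula give $\|e^{-iN\opL_P}f_0-e^{-iN\Lambda}f_N\|_2\lesssim N^{-1}$. The second gives $\|f_0-\chi_0(\opL_P/N^3)f_0\|_2\lesssim N^{-1}$. Since $\|f_N\|_2\simeq1$, it follows that, for large $N$,
\begin{equation}\label{eq:pairing}
|\langle\mm_N(\opL_P)f_0,f_N\rangle|\gtrsim1.
\end{equation}

Let $1<p\le2$, with conjugate exponent $p'$. The powers of $\delta$ cancel in the product $\|f_0\|_p\|f_N\|_{p'}$. Moreover, $\|u\|_p$ and $\|\widetilde w_0\|_p$ are $O(1)$. Interpolating between $L^2$ and $L^\infty$ in \eqref{eq:bloch} and \eqref{eq:ground}, we obtain
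\[
\|f_0\|_p\|f_N\|_{p'}\lesssim\|u\|_{p'}\|\widetilde w_N\|_{p'}\lesssim N^{(1-b)(1/p-1/2)}=N^{-8K(1/p-1/2)}.
\]
Together with \eqref{eq:pairing}, this proves Proposition \ref{prp:lower} for $p\le2$. The kernel of $\mm_N(\opL_P)$ is symmetric, so the case $p>2$ follows by duality.

\section{Proof of the main results}\label{s:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\opL_P$ be the operator of Proposition \ref{prp:fol}. If $P$ has no integer zero, then $\fol_P$ is $15$-tame by Proposition \ref{prp:istame}. Since $11\cdot15\cdot(2n+4)=330(n+2)\le d$, Theorem \ref{thm:tame} gives $\varsigma(\opL_P)=d/2$.

If $P$ has an integer zero, apply \eqref{eq:mhp} to $\mm_N$ and let $N\to\infty$. Proposition \ref{prp:lower} shows that $4s\ge8K|1/p-1/2|$ is necessary. As \eqref{eq:mh} implies \eqref{eq:mhp} for every $p\in(1,\infty)$, we conclude that $\varsigma(\opL_P)\ge K$.
\end{proof}

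\begin{proof}[Proof of Corollary \ref{cor:main}]
Take $n=11$, so that $330(n+2)=4290$. By \cite{Su}, no algorithm decides whether a polynomial $P\in\ZZ[k_1,\dots,k_{11}]$ has an integer zero. Parts (i) and (ii) thus follow from Theorem \ref{thm:main}, with $K>d/2$ and $K>C^2d/2$ respectively.

For (iii), choose $K$ with $2K|1/p-1/2|>d+1$. If $P$ has no integer zero, then the means $(1-t\opL_P)_+^d$ are uniformly bounded on $L^p$, by \eqref{eq:mhp} with $d/2<s<d$. Conversely, suppose that they are uniformly bounded. The identity
\[
\mm_N(\opL_P)=\frac{(-1)^{d+1}}{d!}\int_0^\infty\mm_N^{(d+1)}(\lambda)\,\lambda^d\,(1-\opL_P/\lambda)_+^d\,d\lambda
\]
gives $\|\mm_N(\opL_P)\|_{L^p\to L^p}\lesssim N^{4(d+1)}$. By Proposition \ref{prp:lower}, $P$ has no integer zero.

For (iv), fix $K>d/2$. If $P$ has an integer zero, then ZFC verifies this, and so proves that $\varsigma(\opL_P)\ne d/2$. Suppose that ZFC is consistent and proves $\varsigma(\opL_P)=d/2$ whenever this equality is true. Given $P$, enumerate in parallel the points of $\ZZ^{11}$ and the proofs in ZFC. One eventually finds a zero of $P$ or a proof of the equality, and never both. This would decide whether $P$ has an integer zero, contrary to \cite{Su}.
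\end{proof}

\end{document}
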